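# The Cauchy–Born rule for crystals with free surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Cauchy–Born rule for finite crystals with free and clamped surfaces, in every dimension $d\ge2$, allowing a surface relaxation that does not vanish in the continuum limit. Suppose that a smooth continuum equilibrium is stable, and that the lattices and half-lattices seen locally have stable relaxed states. Then the equilibrium is approximated by exact, stable, locally unique atomistic equilibria, whose boundary layer we identify atom by atom. We verify the hypotheses for an open class of potentials, including stiff Morse and Mie potentials on the triangular and fcc lattices. We also derive the relaxed surface energy, and show that the first-order correction to the deformation obeys the Gurtin–Murdoch surface balance law.

## 1. Introduction

At a free surface, atoms lack neighbours, feel forces of order one, and relax. Ericksen [Er, p. 207] asked whether the Cauchy–Born rule can nevertheless be justified with "zero surface tractions on part of the boundary and given displacements on the remainder".

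The best previous results known to me are the following.

- Global minimisers are treated in [FT, CDKM, BS13], under growth conditions that exclude Lennard-Jones-type potentials.
- Stable atomistic equilibria near continuum solutions were constructed by E and Ming [EM] on the torus, and by Ortner and Theil [OT] on $\mathbb R^d$.
- Braun and Schmidt [BS] treat bounded domains in dimension $d\le4$, with boundary atoms placed so that no boundary layer forms. They leave free surfaces and general boundary data open, and call a rigorous treatment of surface relaxation "out of reach".
- Surface energies without relaxation are derived in [BLL, Ro]. Relaxation is understood for chains [BC, JMOP, BLO, JKST]. Theil [Th] found the relaxed surface energy of a planar mass–spring model, in a scaling regime where the energy is essentially quadratic.

This paper proves three results.

- **Theorem 1** constructs stable equilibria with relaxed surfaces. It assumes stability, but no smallness of the strain or of the relaxation.
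- **Theorem 2** verifies its hypotheses, giving unconditional results for fixed nonlinear potentials.
- **Theorem 3** derives the surface energy and the surface stress.

As in [BS], interactions have finite range and the body is smooth. The free and clamped parts of the boundary may not touch; where they touch, even the linearised continuum strain is in general unbounded.

**Method.** The earlier proofs bound the maximal strain error by its $\ell^2$ norm in lattice units. For a relaxed surface and lattice spacing $\varepsilon$, that norm is of order $\varepsilon^{(1-d)/2}$. We use instead a lattice Morrey norm. It dominates the maximum norm and stays bounded on boundary layers, and the linearised operator is uniformly invertible in it.

The scheme of correcting an approximate solution comes from [EM, OT, BS], and the use of a half-space corrector from [BLO]. The linear estimate combines Campanato's iteration with the compactness method of Avellaneda and Lin [AL]; see [KP, Zh] for rough boundaries in the continuum, and [GR] for implicit function theorems in Morrey-type spaces. We also use the IMS localisation formula.

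## 2. Setting and results

### The model

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be bounded, connected and $C^\infty$, with outer normal $n$. Write $\partial\Omega=\Gamma_N\sqcup\Gamma_D$, where each part is a possibly empty union of components. Let $f,g\in C^\infty(\bar\Omega;\mathbb R^d)$.

We use lattice units. Put $O=\Omega/\varepsilon$. The atoms are the points of $\Lambda=\mathbb Z^d\cap O$, and $t(z)=\operatorname{dist}(z,\partial O)$ is the *depth*. We write $1_T$ for the indicator of $\{t\le T\}$. Fix $r_D>\sqrt d$. Atoms at distance less than $r_D$ from $\Gamma_D/\varepsilon$ are *clamped*, and the others are *mobile*.

Let $\mathcal R=-\mathcal R\subset\mathbb Z^d\setminus\{0\}$ be finite and contain the unit vectors $e_i$. Put
$$S(z)=\{\rho\in\mathcal R:z+\rho\in\Lambda\},\qquad Dv(z)=(v(z+\rho)-v(z))_{\rho\in S(z)}\in(\mathbb R^d)^{\mathcal R},$$
with zero entries for missing bonds. For a matrix $F$ put $F\mathcal R=(F\rho)_{\rho\in\mathcal R}$.

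For each $S\subset\mathcal R$, let $V_S$ be a smooth function of the entries in $S$, with bounded derivatives. Singular potentials are covered by cutting them off away from the relevant configurations. Put $V=V_{\mathcal R}$. The Cauchy–Born density is $W(F)=V(F\mathcal R)$, and the atomistic energy is
$$\mathcal E(Y)=\sum_{z\in\Lambda}V_{S(z)}(DY(z))-\varepsilon\sum_{z\in\Lambda}f_\varepsilon(\varepsilon z)\cdot Y(z).$$
Here $f_\varepsilon=f$ if $\Gamma_D\neq\emptyset$. Otherwise $f_\varepsilon$ is $f$ minus its average over $\varepsilon\Lambda$.

Let $\mathcal U$ be the space of finitely supported $v:\Lambda\to\mathbb R^d$ that vanish on clamped atoms. An *equilibrium* is a map $Y$ with $Y(z)=g(\varepsilon z)/\varepsilon$ on clamped atoms and $\delta\mathcal E(Y)=0$ on $\mathcal U$.

Fix a solution $y\in C^\infty(\bar\Omega;\mathbb R^d)$ of
$$-\operatorname{div}DW(\nabla y)=f\ \text{ in }\Omega,\qquad DW(\nabla y)n=0\ \text{ on }\Gamma_N,\qquad y=g\ \text{ on }\Gamma_D .$$
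The normal derivatives of $y$ and $g$ need not agree. Put $Y^0(z)=y(\varepsilon z)/\varepsilon$ and $\mathbb C=D^2W(\nabla y)$.

To factor out invariances, we choose a space $N$ in one of three ways:

- (a) $\Gamma_D\ne\emptyset$ and $N=\{0\}$.
- (b) $\Gamma_D=\emptyset$ and $N$ consists of the constants.
- (c) $\Gamma_D=\emptyset$, $f=0$, the $V_S$ are rotation invariant, and $N=\{b+Zy:b\in\mathbb R^d,\ Z^T=-Z\}$.

Let $\Pi$ be the $\ell^2(\Lambda)$-orthogonal projection onto $\{\nu(\varepsilon\,\cdot):\nu\in N\}$, and put $\mathcal V=\mathcal U\cap\ker\Pi$.

Norms without a subscript are $\ell^2$ or $L^2$ norms, and $\|\cdot\|_B$ is the $\ell^2$ norm over $\Lambda\cap B$. The *Morrey norm* is
$$[G]_\lambda=\sup_{z\in\Lambda,\ r\ge1}r^{-\lambda/2}\|G\|_{B_r(z)}\ \ge\ \|G\|_\infty .$$

### Hypotheses

The first hypothesis is macroscopic stability.

**(H1)** There is $\kappa>0$ with $\int_\Omega\mathbb C[\nabla\varphi,\nabla\varphi]\ge\kappa\|\nabla\varphi\|^2$ for all $\varphi\in H^1$ that vanish on $\Gamma_D$ and are $L^2$-orthogonal to $N$.

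The second concerns what an atom sees as $\varepsilon\to0$. Let $\omega_\varepsilon$ label each point of $\mathbb Z^d$ as vacant, mobile or clamped. For $z\in\Lambda$ put $X_\varepsilon(z)=(\varepsilon z,\omega_\varepsilon(z+\cdot))$. This lies in the product of $\bar\Omega$ with the space of labellings, which is compact in the product topology. Let $\mathfrak X$ be the compact set of all limits of $X_{\varepsilon_k}(z_k)$ with $\varepsilon_k\to0$.

If $(x,\omega)\in\mathfrak X$, then $\omega$ is an *infinite crystal*, meaning one of the following:

- the perfect lattice, with $O=\mathbb R^d$ and $\Lambda=\mathbb Z^d$;
- a free half-crystal, where $O$ is a half-space, $\mathbb Z^d\cap O\subset\Lambda\subset\mathbb Z^d\cap\bar O$, and all atoms are mobile;
- a clamped half-crystal, which is the same except that atoms with $t<r_D$, and possibly some with $t=r_D$, are clamped.

In the last two cases $x$ lies in $\Gamma_N$ or $\Gamma_D$ respectively, and $O$ has normal $n(x)$. We use the notation $t,S,D,\mathcal U,[\cdot]_\lambda$ for infinite crystals too.

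**(H2)** There are $\kappa,M>0$ and a continuous map $\xi:\mathfrak X\to(\mathbb R^d)^{\mathcal R}$ with the following property. For each $(x,\omega)\in\mathfrak X$ there is a displacement $w$ of the crystal $\omega$ with $Dw(z)=\xi(x,\omega(z+\cdot))$ such that, with $F=\nabla y(x)$:

- **(H2a)** $\sum DV_{S(z)}(F\mathcal R+Dw)\cdot Dv=0$ for all $v\in\mathcal U$, and $Fz+w(z)-\nabla g(x)z$ is constant on the clamped atoms.
- **(H2b)** $[Dw]_{d-1}\le M$, and $Dw=0$ on the perfect lattice.
- **(H2c)** $\sum D^2V_{S(z)}(F\mathcal R+Dw)[Dv,Dv]\ge\kappa\|Dv\|^2$ for all $v\in\mathcal U$.

On the perfect lattice, (H2) is the atomistic stability condition of [BS]. On half-crystals it asks for a stable relaxed state with finite energy per unit area, depending continuously on the environment. This excludes reconstructions that break the translation symmetry of a surface.

Extend $\xi$ continuously to the whole product space. By uniform continuity and (H2b),
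$$\sup\{|\xi(X_\varepsilon(z))|:t(z)\ge T\}\to0\quad\text{as }T\to\infty,\text{ uniformly in }\varepsilon. \tag{1}$$

### Results

**Theorem 1.** *Assume (H1) and (H2). There are $c,C>0$ such that, for all small $\varepsilon$, there is an equilibrium $Y_\varepsilon=Y^0+u_\varepsilon$ with $\Pi u_\varepsilon=0$ and the following properties.*

1. *$[Du_\varepsilon]_{d-1}\le C$. In particular, $(\varepsilon^d\sum|Du_\varepsilon|^2)^{1/2}\le C\varepsilon^{1/2}$.*
2. *$\max_z|Du_\varepsilon(z)-\xi(X_\varepsilon(z))|\to0$ as $\varepsilon\to0$.*
3. *If $\|D(Y-Y_\varepsilon)\|_\infty\le c$, then $\delta^2\mathcal E(Y)[v,v]\ge c\|Dv\|^2$ on $\mathcal V$. Hence $Y_\varepsilon$ is the only equilibrium, and the strict minimiser, among such $Y$ in $Y_\varepsilon+\mathcal V$.*
4. *If the clamped atoms are moved by arbitrary vectors of length at most $c$, there is still an equilibrium with properties 1 and 3.*

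In lattice units, [BS] allows boundary perturbations of bounded Dirichlet energy. Part 4 allows energy of order $\varepsilon^{1-d}$.

The hypotheses are also necessary for parts 1–3 to hold with a continuous $\xi$ that vanishes on the perfect lattice. Indeed, (H2) then follows by passing to local limits, and (H1) by testing part 3 with smooth functions.

**Theorem 2.** *(A) Let $K_S$ be symmetric bilinear forms such that $\sum K_{S(z)}[Dv,Dv]\ge\kappa_0\|Dv\|^2$ on $\mathcal U$ for every infinite crystal, with $\kappa_0>0$. Given $M_0$, there is $\delta>0$ such that (H2) holds whenever, for some matrix $A$ and all $S$,*
$$|DV_S(A\mathcal R)|+|D^2V_S(A\mathcal R)-K_S|\le\delta,\qquad |D^3V_S|\le M_0\ \text{ on }B_1(A\mathcal R),$$
$$|\nabla y-A|\le\delta\ \text{ in }\Omega,\qquad|\nabla g-\nabla y|\le\delta\ \text{ on }\Gamma_D .$$

*(B) Let $A\mathbb Z^d$ be the triangular or fcc lattice, with the $Ae_i$ nearest-neighbour vectors of length $1$. Fix $r_c\ge1$, and let $\mathcal R=\{\rho:0<|A\rho|\le r_c\}$ and*
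$$V_S(\zeta)=\tfrac12\sum_{\rho\in S}\phi_p(|\zeta_\rho|),\qquad \phi_p(r)=r^{-2p}-2r^{-p}\ \text{ or }\ e^{-2p(r-1)}-2e^{-p(r-1)}.$$
*There are $p_0,\delta>0$, independent of $\Omega$, such that the following holds for $p\ge p_0$.*

- *(H2) holds if $\operatorname{dist}(\nabla y,SO(d)A)\le\delta/p$ in $\Omega$ and $|\nabla g-\nabla y|\le\delta/p$ on $\Gamma_D$.*
- *There is a stress-free state $y=\alpha_pAx$ which satisfies (H1) and (H2) in case (c).*
- *In case (a), a solution $y$ satisfying (H1) and (H2) exists whenever $f$ and $g-\alpha_pAx$ are small enough in $C^3$.*

Thus, for these potentials, every sufficiently large crystal of a given smooth shape has a stable relaxed state. The threshold $p_0$ is not explicit, so I make no claim about $p=6$.

For the last result, let $x\in\partial\Omega$ and $t>0$. Let $\omega_{x,t}$ be the free half-crystal $\{z\cdot n(x)<t\}$, and put
$$S_{x,t}=\{\rho\in\mathcal R:\rho\cdot n(x)<t\},\qquad\zeta_{x,t}=\nabla y(x)\mathcal R+\xi(x,\omega_{x,t}).$$
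Hypothesis (H1) implies the Legendre–Hadamard condition. So each matrix $B$ has a unique modification $B^\sharp=B+b\otimes n$ with $\mathbb C(x)[B^\sharp]n=0$.

Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define the *surface energy* $\gamma$ and the *surface stress* $\sigma$ by
$$\gamma(x)=\lim_{T\to\infty}\int_0^\infty\chi(t/T)\,\big[V_{S_{x,t}}(\zeta_{x,t})-W(\nabla y(x))\big]\,dt,$$
$$\sigma(x):B=\lim_{T\to\infty}\int_0^\infty\chi(t/T)\,\big[DV_{S_{x,t}}(\zeta_{x,t})-DV(\nabla y(x)\mathcal R)\big]\cdot B^\sharp\mathcal R\,dt .$$
For pair potentials, setting $\xi=0$ in $\gamma$ gives Rosakis's unrelaxed formula [Ro].

**Theorem 3.** *Assume (H1), (H2) and $\Gamma_D=\emptyset$. Assume, as in [BS], that $V$ is invariant under $(\zeta_\rho)\mapsto(-\zeta_{-\rho})$. Assume also that $n(x)$ is parallel to an integer vector only on a null set of $\partial\Omega$; this holds if $\Omega$ is strictly convex or analytic.*

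*Then the limits defining $\gamma$ and $\sigma$ exist in $L^1(\partial\Omega)$, $\sigma n=0$, and*
$$\varepsilon^d\mathcal E(Y_\varepsilon)=\int_\Omega\big(W(\nabla y)-f\cdot y\big)+\varepsilon\int_{\partial\Omega}\gamma+o(\varepsilon).$$
*With the interpolation $I$ of §3,*
$$\varepsilon\,IY_\varepsilon(\cdot/\varepsilon)=y+\varepsilon y_1+o(\varepsilon)\quad\text{in }L^1(\Omega).$$
*Here $y_1$ is the unique $L^1$ function orthogonal to $N$ such that*
$$\int_\Omega y_1\cdot\operatorname{div}\mathbb C[\nabla\varphi]=\int_{\partial\Omega}\sigma:\nabla\varphi\quad\text{for all }\varphi\in C^\infty(\bar\Omega)\text{ with }\mathbb C[\nabla\varphi]n=0. \tag{2}$$

Equation (2) is the very weak form of $\operatorname{div}\mathbb C[\nabla y_1]=0$ with the boundary condition $\mathbb C[\nabla y_1]n=\operatorname{div}_{\partial\Omega}\sigma$ of Gurtin and Murdoch [GM].

## 3. Lattice calculus

A *crystal* is either $\mathbb Z^d\cap\Omega/\varepsilon$ with $\varepsilon$ small, or an infinite crystal, for which we set $\varepsilon=0$. Constants in $\lesssim$ do not depend on the crystal. The letter $R$ denotes a large fixed radius, which may increase from line to line. We write $h^*(z)$ for the supremum of $|h|$ over the part of its domain in $B_R(z)$. Note that $[\varepsilon+1_R]_{d-1}\lesssim1$.

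Near any boundary point, one of the directions $\pm e_i$ points uniformly inwards. By first walking in that direction, atoms at bounded distance can be joined by a bounded number of unit steps in $\Lambda$. The same walk gives
$$\|v\|_1\lesssim r\|Dv\|_1\quad\text{if $v$ is supported in a ball of radius $r$, with }1\le r\le c/\varepsilon. \tag{3}$$

Give each vacant site the value of $v$ at a fixed nearest atom, and let $Iv$ be the multilinear interpolant. Every $a\in O$ is within $2\sqrt d$ of an atom, and for any such atom $z$,
$$|\nabla Iv(a)|+|Iv(a)-v(z)|\lesssim(Dv)^*(z). \tag{4}$$
An atom nearest to a vacant site has depth at most $1$. Since $r_D>\sqrt d$, it follows that $Iv$ vanishes on the clamped boundary whenever $v$ vanishes on the clamped atoms.

Conversely, let $P\in H^1(O)$ vanish on the clamped boundary. Define $JP(z)$ as the mean of $P$ over $O\cap B_1(z)$ at mobile atoms, and as $0$ at clamped atoms. Poincaré's inequality at unit scale gives
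$$\|JP\|\lesssim\|P\|,\qquad\|DJP\|\lesssim\|\nabla P\|,\qquad\|v-JIv\|\lesssim\|Dv\|\quad(v\in\mathcal U). \tag{5}$$

For $G\in(\mathbb R^d)^{\mathcal R}$ put $\bar G=\sum_\rho G_\rho\otimes\rho$.

**Lemma 4.** *If $G:\bar O\to(\mathbb R^d)^{\mathcal R}$ is Lipschitz, and $G$ or $v$ has bounded support, then*
$$\Big|\sum_\Lambda G\cdot Dv-\int_O\bar G:\nabla Iv\Big|\lesssim\sum_\Lambda\big((\nabla G)^*+1_RG^*\big)|Dv|.$$

*Proof.* If $G$ is supported in a layer of fixed depth, each term on the left obeys the bound, by (4). After a cutoff we may therefore assume that $G$ vanishes in such a layer. Split every bond into unit steps. Both terms then take the form $\sum_{z,i}c_i(z)\cdot(v(z+e_i)-v(z))$, and in both cases $c_i(z)=\bar G(z)e_i+O((\nabla G)^*(z))$. ∎

Now let the crystal be finite and $v\in\mathcal U$, with $\sum v=0$ if $\Gamma_D=\emptyset$. The Poincaré and trace inequalities on $\Omega$, applied to $Iv$, give
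$$\varepsilon\|v\|\lesssim\|Dv\|,\qquad \varepsilon\|v\|_1+\|1_Rv\|_1\lesssim\|Dv\|_1.$$
Comparing sum and integral cube by cube, we obtain
$$\Big|\sum_\Lambda\psi(\varepsilon z)\cdot v(z)-\int_O\psi(\varepsilon\,\cdot)\cdot Iv\Big|\lesssim\|\psi\|_{C^1}\|Dv\|_1 . \tag{6}$$

The residual of the Cauchy–Born state satisfies
$$|\delta\mathcal E(Y^0)[v]|\lesssim\sum(\varepsilon+1_R)|Dv|\qquad(v\in\mathcal U). \tag{7}$$
To see this, put $G=DV(\nabla y(\varepsilon\,\cdot)\mathcal R)$. Then $DV_{S(z)}(DY^0)=G+O(\varepsilon+1_R)$ and $\bar G=DW(\nabla y(\varepsilon\,\cdot))$. The continuum equation gives $\int_O\bar G:\nabla Iv=\varepsilon\int_Of(\varepsilon\,\cdot)\cdot Iv$, so (7) follows from Lemma 4 and (6). If $\Gamma_D=\emptyset$, we first subtract the mean of $v$. This changes neither side of (7), and lets us replace $f_\varepsilon$ by $f$.

Finally, $N$ is a finite-dimensional space of smooth functions, so $\|D\Pi v\|_\infty\lesssim\varepsilon^{d+1}\|v\|_1$. For $v$ as in (3), this gives
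$$\|D\Pi v\|\lesssim(\varepsilon r)^{1+d/2}\|Dv\|. \tag{8}$$

## 4. Morrey estimates

Consider forms $a(u,v)=\sum_\Lambda K(z)[Du,Dv]$ with $K(z)$ symmetric and $|K|\le M$. For any scalar function $\psi$ we have the localisation estimate
$$|a(\psi v,\psi v)-a(v,\psi^2v)|\lesssim\sum|D\psi|^2(v^*)^2 . \tag{9}$$
Indeed, put $E_\rho=(D_\rho\psi)\,v(z+\rho)$ and $E'_\rho=(D_\rho\psi)^2v(z+\rho)$. The summands on the left differ by exactly $K[E,E]-K[Dv,E']$.

Call $a$ *admissible*, with constants $\kappa,M$, if:

- **(A1)** $a(v,v)\ge\kappa\|Dv\|^2$ for all $v\in\mathcal U$ supported in a ball of radius $\kappa/\varepsilon$.
- **(A2)** $[K-K_0]_{d-1}\le M$ for some field $K_0$ with $|K_0|\le M$ and Lipschitz constant at most $M\varepsilon$.

For a linear functional $\ell$ on $\mathcal U$, put
$$|\ell|_{z,r}=\sup\{|\ell(v)|:v\in\mathcal U,\ \operatorname{supp}v\subset B_r(z),\ \|Dv\|\le1\},\qquad[\ell]_\lambda=\sup_{z\in\Lambda,\,r\ge1}r^{-\lambda/2}|\ell|_{z,r}.$$
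If $|\ell(v)|\le\sum|G||Dv|$, then $[\ell]_\lambda\lesssim[G]_\lambda$.

**Lemma 5.** *Let $\mu<d$ and fix $\kappa,M$. There are $\theta\in(0,1)$ and $r_0,c_0,C>0$ with the following property. For every admissible form, every $u$ vanishing on clamped atoms, every atom $z$ and every $r$ with $r_0\le r\le c_0/\varepsilon$,*
$$\|Du\|_{B_{\theta r}(z)}\le\theta^{\mu/2}\|Du\|_{B_r(z)}+C|a(u,\cdot)|_{z,r}.$$

*Proof.* Fix $\theta<1/50$ and suppose that no $r_0,c_0,C$ work. After translating and normalising, we obtain crystals, forms $a_k$ and functions $u_k$ with $r_k\to\infty$, $\varepsilon_kr_k\to0$ and
$$\|Du_k\|_{B_{r_k}}^2=r_k^d,\qquad\|Du_k\|_{B_{\theta r_k}}^2\ge\theta^\mu r_k^d,\qquad|a_k(u_k,\cdot)|_{0,r_k}=o(r_k^{d/2}).$$

*Compactness.* Along a subsequence, $K_{0,k}(0)\to K_*$, and $O_k/r_k$ converges locally in $C^1$ to a set $H$, which is a half-space or $\mathbb R^d$. We may assume that the nearest boundary is always free or always clamped. Let $B=B_{1/5}$ if $\operatorname{dist}(0,\partial H)\ge1/4$, and $B=B_{3/4}$ otherwise. Put
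$$U_k(x)=\big(Iu_k(r_kx)-c_k\big)/r_k .$$
Here $c_k=0$ if $B$ meets a clamped boundary, and otherwise $c_k$ is the mean of $Iu_k$ over $O_k\cap r_kB$.

By (4) and Poincaré's inequality, $U_k$ is bounded in $H^1$ of the uniformly Lipschitz domains $B\cap O_k/r_k$. After extension to $B$, a subsequence converges weakly in $H^1$ and strongly in $L^2$ to some $U$. The limit has zero trace on a clamped boundary.

*The limit equation.* Put $\mathbb C_*[F,F']=K_*[F\mathcal R,F'\mathcal R]$. Let $\varphi\in C_c^\infty(\mathbb R^d;\mathbb R^d)$, vanishing near $\partial H$ in the clamped case, and put $v_k=r_k\varphi(\cdot/r_k)$. By (A2), the mean of $|K_k-K_*|^2$ over the atoms in $B_{Lr_k}$ tends to zero for each $L$. Hence (A1), applied to $v_k$, gives
$$\int_H\mathbb C_*[\nabla\varphi,\nabla\varphi]\ge\kappa\int_H|\nabla\varphi|^2.$$
If $\operatorname{supp}\varphi\subset B$, Lemma 4 with $G=K_*[\nabla\varphi(\cdot/r_k)\mathcal R]$ gives
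$$\int_H\mathbb C_*[\nabla U,\nabla\varphi]=\lim r_k^{-d}a_k(u_k,v_k)=0 .$$
So $U$ solves a coercive system with constant coefficients, with homogeneous Dirichlet or natural conditions on a flat boundary. The standard difference-quotient estimates [McL, Ch. 4] give $|\nabla U|\le C_0$ on $H\cap B_{1/8}$, with $C_0$ independent of $\theta$.

*Return to the lattice.* Let $b=0$ if $B_{3\theta}$ meets a clamped boundary, and $b=U(0)$ otherwise. Then $|U-b|\le6C_0\theta$ on $H\cap B_{3\theta}$. Put $\tilde u_k=u_k-c_k-r_kb$. By (4) and strong convergence,
$$\limsup\, r_k^{-d-2}\|\tilde u_k\|^2_{B_{5\theta r_k/2}}\lesssim\theta^{d+2}.$$
Let $\psi_k$ be a standard cutoff between $B_{3\theta r_k/2}$ and $B_{2\theta r_k}$. For large $k$ we have $\psi_k\tilde u_k\in\mathcal U$ and $\|D(\psi_k^2\tilde u_k)\|=O(r_k^{d/2})$. By (A1) and (9),
$$\kappa\theta^\mu r_k^d\le a_k(\psi_k\tilde u_k,\psi_k\tilde u_k)\le o(r_k^d)+C_1\theta^dr_k^d,$$
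where $C_1$ is independent of $\theta$. This is false if $\theta$ was chosen small enough. ∎

**Proposition 6.** *Let $d-1\le\lambda<d$ and let $a$ be admissible.*

*(a) Let the crystal be finite, and suppose $a(v,v)\ge\kappa\|Dv\|^2$ on $\mathcal V$. If $u\in\mathcal V$ solves $a(u,\cdot)=\ell$ on $\mathcal V$, then $[Du]_\lambda\lesssim[\ell]_\lambda$.*

*(b) Let the crystal be infinite and $[G]_\lambda<\infty$. There is a $u$, vanishing on clamped atoms, with $a(u,v)=\sum G\cdot Dv$ on $\mathcal U$ and $[Du]_\lambda\lesssim[G]_\lambda$. The gradient $Du$ is unique among solutions with $[Du]_\lambda<\infty$.*

*Proof.* Fix $\mu\in(\lambda,d)$. Suppose $|a(u,\cdot)|_{z,r}\le\beta r^{\lambda/2}$ for $1\le r\le r_1$, where $r_1\le c_0/\varepsilon$. Iterating Lemma 5, and using monotonicity in $r$ below $r_0$, we get
$$r^{-\lambda/2}\|Du\|_{B_r(z)}\lesssim(r/r_1)^{(\mu-\lambda)/2}\,r_1^{-\lambda/2}\|Du\|_{B_{r_1}(z)}+\beta\qquad(1\le r\le r_1). \tag{10}$$

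(a) Coercivity gives $\|Du\|\lesssim\varepsilon^{-\lambda/2}[\ell]_\lambda$. For $v\in\mathcal U$ supported in $B_r(z)$, with $r\le c/\varepsilon$, we have
$$a(u,v)=\ell(v)+a(u,\Pi v)-\ell(\Pi v).$$
By (8), this is $O(r^{\lambda/2}[\ell]_\lambda\|Dv\|)$. Now apply (10) with $r_1=c/\varepsilon$. Larger radii are covered by the bound on $\|Du\|$.

(b) For finitely supported $G$, solve by Lax–Milgram in the $\ell^2$-closure of $D\mathcal U$, and let $r_1\to\infty$ in (10). For general $G$, truncate and take a pointwise subsequential limit. Uniqueness follows from (10) with $\beta=0$ and $r_1\to\infty$. ∎

## 5. Proof of Theorem 1

### Gluing the half-crystals

**Lemma 7.** *There are displacements $\hat u$ with $\Pi\hat u=0$ such that $\hat Y=Y^0+\hat u$ satisfies the clamping condition and*
$$[D\hat u]_{d-1}\lesssim1,\qquad\|D\hat u-\xi\circ X_\varepsilon\|_\infty\to0 .$$

*Proof.* Let $b=(g-y)(\varepsilon\,\cdot)/\varepsilon$ on clamped atoms and $b=0$ elsewhere. This function is bounded, because $g=y$ on $\Gamma_D$.

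Fix a large $L$. Take a partition of unity $(\psi_j)$ with bounded overlap, supports of diameter $O(L)$, and Lipschitz constants $O(1/L)$. Keep only those $j$ whose support contains an atom of depth at most $L$. For each of them, choose an atom $z_j$ of depth at most $1$ within distance $O(L)$ of the support.

By compactness, $\max_z\operatorname{dist}(X_\varepsilon(z),\mathfrak X)\to0$. Let $(x_j,\omega_j)\in\mathfrak X$ be nearest to $X_\varepsilon(z_j)$. Uniformly in $j$, we have $x_j-\varepsilon z_j\to0$, and the two labellings agree on a ball whose radius tends to infinity.

Let $w_j$ be the displacement that (H2) assigns to $(x_j,\omega_j)$, translated to $z_j$ and normalised by $w_j(z_j)=b(z_j)$. On the $R$-neighbourhood of $\operatorname{supp}\psi_j$, as $\varepsilon\to0$:

- $Dw_j=\xi\circ X_\varepsilon+o(1)$, by uniform continuity of $\xi$;
- $w_j=b+o(1)$ on clamped atoms, by (H2a);
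- $|w_j|\lesssim L^{1/2}$, because (H2b), (4) and Morrey's Dirichlet growth theorem bound the $C^{1/2}$ seminorm of $Iw_j$.

Set $u^L=\sum_j\psi_jw_j$ on mobile atoms and $u^L=b$ on clamped atoms. For $\varepsilon\le\varepsilon(L)$,
$$Du^L=\sum_j\psi_jDw_j+O(L^{-1/2}1_{CL}).$$
Both terms have $[\cdot]_{d-1}$ bounded independently of $L$. For the first, use (H2b) and the fact that a ball of radius $r$ meets $O(1+(r/L)^{d-1})$ supports. For the second, use $[1_{CL}]_{d-1}\lesssim L^{1/2}$.

Moreover, $\sum\psi_j=1$ on atoms of depth at most $L$. So (1) shows that $\limsup_{\varepsilon\to0}\|Du^L-\xi\circ X_\varepsilon\|_\infty$ tends to $0$ as $L\to\infty$. Let $L=L(\varepsilon)\to\infty$ slowly, and put $\hat u=u^L-\Pi u^L$. This last correction is harmless, since $\|D\Pi u^L\|_\infty\lesssim\varepsilon^2L^{3/2}\le\varepsilon$. ∎

From now on, put $\ell=\delta\mathcal E(\hat Y)$ and $a=\delta^2\mathcal E(\hat Y)$. Thus $K=D^2V_{S(z)}(D\hat Y)$. With $K_0=D^2V(\nabla y(\varepsilon\,\cdot)\mathcal R)$ we have
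$$|K-K_0|\lesssim\varepsilon+1_R+|D\hat u|,$$
so (A2) holds.

If $X_{\varepsilon_k}(z_k)\to(x,\omega)$, then $D\hat Y(z_k+\cdot)\to\nabla y(x)\mathcal R+Dw$ on every bond of $\omega$. Every sequence of atoms with $\varepsilon_k\to0$ has such a subsequence. Therefore (H2a) implies that the forces on mobile atoms tend to zero uniformly:
$$|\ell(v)|\le o(1)\|v\|_1\qquad(v\in\mathcal U). \tag{11}$$

In the same way, (H2c) implies that for fixed $L$ and small $\varepsilon$, we have $a(v,v)\ge\frac\kappa2\|Dv\|^2$ for all $v\in\mathcal U$ supported in a ball of radius $L$. Take a partition $\sum\psi_j^2=1$ at scale $L$, and apply (9) to the form $a-\frac\kappa2\langle D\cdot,D\cdot\rangle$. The total error is $O(L^{-2}\|v\|^2)$. Since $L$ is arbitrary,
$$a(v,v)\ge\tfrac\kappa2\|Dv\|^2-o(1)\|v\|^2\qquad(v\in\mathcal U). \tag{12}$$

### Global stability

Inequality (12) controls short waves, and (H1) controls long waves. The next lemma separates the two. Its implied constants do not depend on $\eta$ or $T$.

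**Lemma 8.** *Given $\eta\in(0,1)$ and $T\ge1$, there is a constant $C'$ such that the following holds for small $\varepsilon$. Every $v\in\mathcal V$ with $\|Dv\|\le1$ splits in $\mathcal U$ as $v=v_1+v_2+v_3$, with $\|Dv_i\|\lesssim1$ and*
$$\|1_TDv_1\|+\|Dv_2\|+|a(v_1,v_3)|\lesssim\eta,\qquad\|v_3\|\le C',\qquad a(v_1,v_1)\ge c\|Dv_1\|^2-C\eta .$$

*Proof.* By (1) and Lemma 7, we may increase $T$ so that $T\ge R$ and $|K-K_0|\le\eta$ at depth greater than $T$.

Decompose $Iv$ spectrally for $\sqrt{-\Delta}$ on $O$, with Dirichlet conditions on the clamped boundary and Neumann conditions on the rest. Put $\tau_0=\eta^2/T$ and $\tau_{j+1}=(\eta\tau_j)^2$. The spectral bands are orthogonal for the Dirichlet integral. So, for some $j\le\eta^{-2}$, the part $P_2$ in the band $(\tau_{j+1},\tau_j]$ satisfies $\|\nabla P_2\|\lesssim\eta$.

Write $\tau=\tau_{j+1}$ and $Iv=P+P_2+P_3$, where $P$ has spectrum in $[0,\tau]$. Define
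$$v_1=JP,\qquad v_2=JP_2,\qquad v_3=(v-JIv)+JP_3 .$$
By (5), $\|Dv_i\|\lesssim1$, $\|Dv_2\|\lesssim\eta$ and $\|v_3\|\lesssim\tau_j^{-1}=\eta\tau^{-1/2}$.

For $\varepsilon\le\tau$, elliptic regularity on $\Omega$ and rescaling give $\|\nabla^kP\|\lesssim_k\tau^{k-1}$ for $k\ge1$. We combine this with Sobolev's inequality at unit scale and the trace inequality $\|1_sh\|^2\lesssim s(\|h\|\|\nabla h\|+\varepsilon\|h\|^2)$. This yields
$$\|(\nabla P)^*\|\lesssim1,\qquad\|(\nabla^2P)^*\|\lesssim\tau,\qquad\|1_s(\nabla P)^*\|^2\lesssim s\tau\quad(s=R,T).$$

We have $Dv_1=\nabla P\,\mathcal R+O((\nabla^2P)^*+1_R(\nabla P)^*)$ and $T\tau\le\eta^2$. Hence, with $G=K_0[\nabla P\,\mathcal R]$,
$$\|1_TDv_1\|+\|Dv_1-\nabla P\,\mathcal R\|+\|KDv_1-G\|\lesssim\eta .$$
Summation by parts gives
$$|a(v_1,v_3)|\lesssim\eta+\Big|\sum G\cdot Dv_3\Big|\lesssim\eta+\|(\nabla G)^*+1_RG^*\|\,\|v_3\|\lesssim\eta+\tau^{1/2}\|v_3\|\lesssim\eta .$$

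Comparing a Riemann sum with its integral, we also get
$$a(v_1,v_1)=\int_O\mathbb C(\varepsilon\,\cdot)[\nabla P,\nabla P]+O(\eta).$$
Let $P_N$ be the $L^2$ projection of $P$ onto $N(\varepsilon\,\cdot)$. From $\Pi v=0$, (6) and $\|P-Iv\|\lesssim1/\tau$, we get $\|\nabla P_N\|\lesssim\varepsilon\|P_N\|\lesssim\varepsilon/\tau\to0$. So (H1) bounds the last integral below by $\kappa\|\nabla P\|^2-o(1)$. Now use (5). ∎

For $v\in\mathcal V$ with $\|Dv\|=1$, Lemma 8 and (12) give
$$a(v,v)\ge c\big(\|Dv_1\|^2+\|Dv_3\|^2\big)-C\eta-o(1),\qquad\|Dv_1\|+\|Dv_3\|\ge1-C\eta .$$
Fixing $\eta$ small, we conclude that for small $\varepsilon$,
$$a(v,v)\ge c\|Dv\|^2\quad\text{on }\mathcal V. \tag{13}$$
By (8), this implies (A1). Hence Proposition 6(a) applies to $a$.

### The exact equilibrium

Let $\lambda=d-\frac12$. By (7), $|\ell(v)|\lesssim\sum(\varepsilon+1_R+|D\hat u|)|Dv|$, so $[\ell]_{d-1}\lesssim1$. Balls of radius at least $L$ therefore contribute $O(L^{-1/4})$ to $[\ell]_\lambda$. For fixed $L$, smaller balls contribute $o(1)$, by (11) and (3). Thus
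$$[\ell]_\lambda\to0 .$$

Let $b'$ be the extra displacement of the clamped atoms in part 4, extended by zero, and put $\beta=\|b'\|_\infty$. For parts 1–3 take $b'=0$. Then $[Db']_\lambda\le[Db']_{d-1}\lesssim\beta$.

Write $\delta\mathcal E(\hat Y+e)=\ell+a(e,\cdot)+\Theta(e)$. For $\lambda'\in\{d-1,\lambda\}$, Taylor's formula gives
$$[\Theta(e)-\Theta(e')]_{\lambda'}\lesssim(\|De\|_\infty+\|De'\|_\infty)\,[De-De']_{\lambda'} .$$
Let $a^{-1}$ be the solution operator of Proposition 6(a). Since $\|\cdot\|_\infty\le[\cdot]_\lambda$, the map
$$e\mapsto b'-a^{-1}\big(\ell+a(b',\cdot)+\Theta(e)\big)$$
is a contraction of $\{e\in b'+\mathcal V:[De]_\lambda\le C([\ell]_\lambda+\beta)\}$ when $\varepsilon$ and $\beta$ are small. Let $e$ be its fixed point and put $Y_\varepsilon=\hat Y+e$. Then $\delta\mathcal E(Y_\varepsilon)=0$ on $\mathcal V$, and $\|De\|_\infty\lesssim o(1)+\beta$.

Part 2 follows from Lemma 7, and the Hessian bound in part 3 follows from (13). Proposition 6(a) with exponent $d-1$ gives
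$$[De]_{d-1}\lesssim1+\|De\|_\infty[De]_{d-1}.$$
Absorbing the last term proves part 1.

It remains to show that $\delta\mathcal E(Y_\varepsilon)$ vanishes on all of $\mathcal U$. In case (a), $\mathcal V=\mathcal U$. In case (b), it vanishes on constants by translation invariance. In case (c), it vanishes on every $b+\varepsilon ZY_\varepsilon$ with $Z$ skew. By part 1 and Poincaré's inequality, these fields differ from $b+Zy(\varepsilon\,\cdot)$ by $o(1)$ in mean square. Together with $\mathcal V$ they therefore span $\mathcal U$. ∎

## 6. Proof of Theorem 2

**Part (A).** Fix an infinite crystal and matrices $F,F'$ within $2\delta$ of $A$. They stand for $\nabla y(x)$ and $\nabla g(x)$. On a free half-crystal we assume $DW(F)n=0$. On a clamped one we assume $F'-F=\beta\otimes n$ for some vector $\beta$. The boundary conditions for $y$ guarantee these assumptions on $\mathfrak X$. The matrix $F'$ plays no role unless there are clamped atoms.

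Put $b=-t(z)\beta$ on clamped atoms and $b=0$ elsewhere, so that $[Db]_{d-1}\lesssim\delta$. Up to adding a constant to $w$, the clamping condition in (H2a) says that $w=b$ on clamped atoms.

Apply Lemma 4 to the constant $G=DV(F\mathcal R)=O(\delta)$. The integral vanishes by the divergence theorem, so
$$\Big|\sum DV_{S(z)}(F\mathcal R)\cdot Dv\Big|\lesssim\delta\sum1_R|Dv|\qquad(v\in\mathcal U).$$
By Hahn–Banach, this functional equals $\sum G_0\cdot Dv$ for some $G_0$ with $|G_0|\lesssim\delta1_R$. The equation in (H2a) becomes
$$\sum K_{S(z)}[Dw,Dv]=-\sum\big(G_0+\Theta_{S(z)}(Dw)\big)\cdot Dv,$$
where $\Theta_S(\zeta)=DV_S(F\mathcal R+\zeta)-DV_S(F\mathcal R)-K_S\zeta$.

The form on the left is admissible. On $|\zeta|\le\delta_1$, the map $\Theta_S$ has Lipschitz constant $O(\delta+\delta_1)$. Choose $\delta_1$ small and then $\delta\ll\delta_1$. Proposition 6(b) and the contraction principle give exactly one solution $Dw$ with $[Dw]_{d-1}\le\delta_1$. It vanishes on the perfect lattice, and (H2c) follows by perturbation.

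By uniqueness, $Dw$ is covariant under lattice translations. A pointwise limit of such solutions, along a convergent sequence of data $(F,F',\omega)$, solves the limit problem and obeys the same bound. So uniqueness also shows that $Dw(0)$ is continuous in the data. Put $\xi(x,\omega)=Dw(0)$.

**Part (B).** Consider $\tilde V_S(\zeta)=V_S(A\mathcal R+\zeta/p)$. For both families of potentials, as $p\to\infty$,
$$\tilde V_S(\zeta)\to\tfrac12\sum_{\rho\in S,\ |A\rho|=1}m(A\rho\cdot\zeta_\rho)\quad\text{in }C^3_{\rm loc},\qquad m(s)=e^{-2s}-2e^{-s}.$$
The limit has zero gradient at $0$, and Hessian
$$K_S[\zeta,\zeta]=\sum_{\rho\in S,\,|A\rho|=1}(A\rho\cdot\zeta_\rho)^2.$$

*A Korn inequality up to the surface.* We show that these forms satisfy the assumption of (A).

The nearest-neighbour vectors do not lie in a union of two hyperplanes through $0$. For $d=2$ this is clear. For fcc they are the six edge directions of a tetrahedron. A plane contains at most three of these, and three only if they belong to one face, while any two faces share an edge.

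By symmetry and compactness, there is therefore $c>0$ such that, for every unit vector $n$, the nearest-neighbour vectors with $\rho\cdot n\le-c$ span $\mathbb R^d$. So every atom of a half-crystal has $d$ independent bonds to atoms that are deeper by at least $c$.

Fix a large $r$. Suppose that $K_S[Dv,Dv]$ vanishes on a much larger ball $B_{r'}(z)$. Away from the surface, the lattice is tiled by triangles, or by regular tetrahedra and octahedra. These cells are infinitesimally rigid and meet in full faces. Hence $v$ is a single infinitesimal rigid motion $z\mapsto b+ZAz$ there, with $Z$ skew. By the previous paragraph, this extends in boundedly many steps to all atoms of $B_{r+R}(z)$.

Only finitely many configurations occur in $B_{r'}(z)$, up to translation. So for every $v$,
$$\min_{Z\text{ skew}}\|D(v-ZA\,\cdot)\|^2_{B_r(z)}\lesssim\sum_{B_{r'}(z)}K_S[Dv,Dv]. \tag{14}$$
On $O'=\{t>\sqrt d\}$, the interpolation reproduces affine maps. Summing (14) therefore bounds $\|\operatorname{sym}(\nabla Iv\,A^{-1})\|^2_{L^2(O')}$ by $C\sum K_S[Dv,Dv]$. For finitely supported $v$, Korn's inequality on a half-space or on $\mathbb R^d$ gives the same bound for $\|\nabla Iv\|^2_{L^2(O')}$.

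Each $B_r(z)$ contains a lattice cube in $O'$. So the sum over $z$ of the squares of the minimising matrices in (14) obeys the same bound. Hence $\|Dv\|^2\lesssim\sum K_S[Dv,Dv]$.

*Verification of (H2).* For large $p$, the construction in (A) applies to $\tilde V_S$ with reference matrix $0$. It gives relaxed states $w_{F,F'}$ for $V_S$, depending continuously on the data, whenever $F$ and $F'$ are within a small multiple of $1/p$ of $A$. Let $Q(x)$ be the rotation in the polar decomposition of $\nabla y(x)A^{-1}$. By rotation invariance, $Q\,w_{Q^T\nabla y,\,Q^T\nabla g}$ satisfies (H2).

*Verification of (H1).* The function $s\mapsto W((1+s/p)A)$ converges in $C^2_{\rm loc}$ to a positive multiple of $m$. So it has a critical point $s_p\to0$. Put $\alpha_p=1+s_p/p$.

The symmetric matrix $DW(\alpha_pA)A^T$ commutes with the point group and has trace zero, so it vanishes. By rotation invariance, $D^2W(\alpha_pA)[BA,BA]$ then depends only on $\operatorname{sym}B$. Divided by $p^2$, it converges to $\sum_{|A\rho|=1}(A\rho\cdot BA\rho)^2$, which is positive definite on symmetric $B$. Korn's inequality now gives (H1) in cases (a) and (c).

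In case (a), the implicit function theorem in $C^{2,1/2}$ and elliptic regularity give smooth solutions for nearby data. Both (H1) and the strain bounds persist under small $C^1$ perturbations. ∎

## 7. Proof of Theorem 3

Write $u=u_\varepsilon$ and $U_\varepsilon=Iu(\cdot/\varepsilon)$. Theorem 1 and Cauchy–Schwarz give
$$\varepsilon^{d-1}\|Du\|^2\lesssim1,\qquad\varepsilon^d\|Du\|_1\lesssim\varepsilon^{1/2},\qquad\|U_\varepsilon\|_{W^{1,1}(\Omega)}\lesssim\varepsilon^{-1/2}. \tag{15}$$

### The relaxation energy stays at the surface

**Lemma 9.** *As $T\to\infty$,*
$$\vartheta(T):=\limsup_{\varepsilon\to0}\Big(\max_{t>T}|Du|+\varepsilon^{d-1}\sum_{t>T}|Du|^2\Big)\to0 .$$

*Proof.* The maximum is handled by (1) and part 2 of Theorem 1. Given $\eta$, choose $T\ge R$ such that $|Du|+|D\hat u|\le\eta$ at depth greater than $T$, for small $\varepsilon$. Expanding $\delta\mathcal E(Y^0+u)=0$ gives
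$$a(u,\varphi)=-\delta\mathcal E(Y^0)[\varphi]+O\Big(\sum(|Du|+|D\hat u|)\,|Du|\,|D\varphi|\Big).$$
Put $v=c\,\varepsilon^{(d-1)/2}u\in\mathcal V$, with $c$ fixed so that $\|Dv\|\le1$. By (7), for small $\varepsilon$,
$$|a(v,\varphi)|\lesssim\|1_TD\varphi\|+\eta\|D\varphi\|\qquad(\varphi\in\mathcal U).$$

Split $v$ by Lemma 8. Taking $\varphi=v_1$ gives $a(v_1,v_1)\lesssim\eta$, and hence $\|Dv_1\|^2\lesssim\eta$.

Next let $T'\ge\max(T+R,\,C'/\eta)$ and $\psi=1-\chi(t/T')$. Taking $\varphi=\psi^2v_3$ gives $|a(v_3,\psi^2v_3)|\lesssim\eta^{1/2}$. By (9) and (12), $\|D(\psi v_3)\|^2\lesssim\eta^{1/2}+o(1)$. Therefore $\sum_{t>2T'+R}|Dv|^2\lesssim\eta^{1/2}+o(1)$. ∎

### Equidistribution

Extend $t$ as a signed distance, positive inside $O$. Let $\pi(z)\in\partial\Omega$ be the point nearest to $\varepsilon z$.

**Lemma 10.** *For continuous $H$, smooth $\psi$ and fixed $T$,*
$$\varepsilon^{d-1}\sum_\Lambda\chi(t/T)\,H(X_\varepsilon)\to\int_{\partial\Omega}\int_0^\infty\chi(t/T)\,H(x,\omega_{x,t})\,dt\,dS, \tag{16}$$
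$$\varepsilon^d\sum_\Lambda\psi(\varepsilon z)=\int_\Omega\psi+o(\varepsilon). \tag{17}$$

*Proof.* Let $\mu$ be a vague subsequential limit of the locally bounded measures $\varepsilon^{d-1}\sum_{z\in\mathbb Z^d}\delta_{(\pi(z),t(z))}$ on $\partial\Omega\times\mathbb R$. Put $\theta_a(x,t)=(x,t-a\cdot n(x))$. For bounded $a$ and $t(z)$,
$$(\pi,t)(z+a)=\theta_a(\pi(z),t(z))+O(\varepsilon).$$
Hence $\mu$ is invariant under $\theta_a$ for $a\in\mathbb Z^d$. Moreover, with $Q=[-\frac12,\frac12]^d$, tubular coordinates give
$$\int_Q(\theta_a)_\#\mu\,da=dS\otimes dt .$$
In particular, $\mu$ gives no mass to the fibres over a null set of $\partial\Omega$.

For almost every $x$, the group $n(x)\cdot\mathbb Z^d$ is dense in $\mathbb R$. Disintegrating in $x$, we see that $\mu$ is invariant under every $\theta_a$. So $\mu$ equals its average, $dS\otimes dt$.

If $(\pi(z),t(z))\to(x,t)$ with $t>0$ and $t\notin n(x)\cdot\mathbb Z^d$, then $X_\varepsilon(z)\to(x,\omega_{x,t})$. The exceptional pairs form a null set, so (16) follows. This also shows that $(x,\omega_{x,t})\in\mathfrak X$ almost everywhere.

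For (17), apply the midpoint rule on the cubes $z+Q$. Interior cubes contribute a total error of $O(\varepsilon^2)$. The error from boundary cubes, divided by $\varepsilon$, converges to
$$\int_{\partial\Omega}\psi\int_{\mathbb R}\big(1_{\{t>0\}}-|\{a\in Q:a\cdot n<t\}|\big)\,dt\,dS.$$
This vanishes because the inner integrand is odd in $t$. ∎

### Surface excesses

Extend $y$ smoothly beyond $\Omega$, and let $\zeta^0(z)=(Y^0(z+\rho)-Y^0(z))_{\rho\in\mathcal R}$.

**Lemma 11.** *Let $\Phi_S(x,\zeta)$ be smooth and depend only on $x$ and the entries in $S$. Put $\Phi=\Phi_{\mathcal R}$ and $G(x)=D_\zeta\Phi(x,\nabla y(x)\mathcal R)$. Suppose that $\bar Gn=0$ on $\partial\Omega$. Then*
$$\Phi^T(x)=\int_0^\infty\chi(t/T)\big[\Phi_{S_{x,t}}(x,\zeta_{x,t})-\Phi(x,\nabla y(x)\mathcal R)\big]dt$$
*converges in $L^1(\partial\Omega)$ to a limit $\Phi^\infty$ as $T\to\infty$, and*
$$E_\varepsilon:=\varepsilon^{d-1}\sum_\Lambda\big[\Phi_{S(z)}(\varepsilon z,DY_\varepsilon)-\Phi(\varepsilon z,\zeta^0)\big]+\int_\Omega\operatorname{div}\bar G\cdot U_\varepsilon\ \longrightarrow\ \int_{\partial\Omega}\Phi^\infty .$$

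*Proof.* Let $T>2R$, and split the sum with the weights $\chi=\chi(t/T)$ and $1-\chi$. The first part converges to $\int\Phi^T$, by (16) and part 2 of Theorem 1.

Linearise the second part in $Du$, and apply Lemma 4 to $(1-\chi)G(\varepsilon\,\cdot)$. The result is $\int_\Omega(1-\chi)\bar G:\nabla U_\varepsilon$, with an error bounded by a constant times
$$\varepsilon^{d-1}\sum_{t>T}|Du|^2+\frac{\varepsilon^{d-1}}T\sum_{T-R<t<2T+R}|Du|+\varepsilon^d\|Du\|_1\ \lesssim\ \vartheta(T-R)+o(1).$$

Since $\bar Gn=0$ on the boundary, $\operatorname{div}(\chi\bar G)$ is bounded uniformly in $\varepsilon$. It is supported within $2\varepsilon T$ of $\partial\Omega$. Integrating by parts, we find
$$\int_\Omega(1-\chi)\bar G:\nabla U_\varepsilon=-\int_\Omega\operatorname{div}\bar G\cdot U_\varepsilon+O(\varepsilon T\|U_\varepsilon\|_{W^{1,1}}).$$
The last term is $o(1)$ by (15). Hence
$$\limsup_{\varepsilon\to0}\Big|E_\varepsilon-\int_{\partial\Omega}\Phi^T\Big|\le C\vartheta(T-R).$$

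Here $C$ depends on $\Phi$ only through bounds for $G$ and $D_\zeta^2\Phi$. The same estimate therefore holds for $\psi(x)\Phi_S$, for any smooth $\psi$ with $|\psi|\le1$. Comparing two values $T,T'$ and taking the supremum over $\psi$ gives
$$\|\Phi^T-\Phi^{T'}\|_{L^1}\le C\vartheta(T-R)+C\vartheta(T'-R).$$
Both claims now follow from Lemma 9. ∎

### The two expansions

The symmetry of $V$ fixes each array $B\mathcal R$ and reverses the sign of each array $h=(\nabla^2\varphi[\rho,\rho])_\rho$. Therefore
$$DV(F\mathcal R)\cdot h=0,\qquad D^2V(F\mathcal R)[B\mathcal R,h]=0. \tag{18}$$
The continuum equation gives $\int_\Omega f=0$, so $f_\varepsilon-f=o(\varepsilon)$ by (17).

*Energy.* Apply Lemma 11 with $\Phi_S=V_S$. Then $\bar G=DW(\nabla y)$, so $\bar Gn=0$ and $\operatorname{div}\bar G=-f$, while $\Phi^\infty=\gamma$. By (18), $V(\zeta^0)=W(\nabla y)+O(\varepsilon^2)$. Using $\sum u=0$, we obtain
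$$\varepsilon^{d-1}\mathcal E(Y_\varepsilon)=\varepsilon^{d-1}\sum_\Lambda\big(W(\nabla y)-f\cdot y\big)(\varepsilon z)+\int_{\partial\Omega}\gamma+\Big(\int_\Omega f\cdot U_\varepsilon-\varepsilon^d\sum_\Lambda f(\varepsilon z)\cdot u\Big)+o(1).$$
The last bracket is $O(\varepsilon^{1/2})$, by (6) and (15). Now (17) gives the energy expansion.

*Stress.* Let $B(x)$ be a smooth matrix field with $\mathbb C[B]n=0$ on $\partial\Omega$. Lemma 11 applies to $\Phi_S=DV_S(\zeta)\cdot B(x)\mathcal R$, for which $\bar G=\mathbb C[B]$. Choosing $B$ to extend $B_0^\sharp$, for constant matrices $B_0$, shows that $\sigma$ exists in $L^1$. By linearity, $\Phi^\infty=\sigma:B$ for every such field $B$. Since $(b\otimes n)^\sharp=0$, we have $\sigma n=0$.

Now take $B=\nabla\varphi$ with $\varphi$ as in (2), and test the equilibrium equation with $v=\varphi(\varepsilon\,\cdot)/\varepsilon$. We have $Dv=\nabla\varphi\,\mathcal R+\frac\varepsilon2h+O(\varepsilon^2)$ on existing bonds. By (18) and (15),
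$$0=\varepsilon^{d-1}\sum_\Lambda\big[\Phi_{S(z)}(\varepsilon z,DY_\varepsilon)-(f\cdot\varphi)(\varepsilon z)\big]+o(1).$$
Again by (18), $\Phi(\varepsilon z,\zeta^0)=DW(\nabla y):\nabla\varphi+O(\varepsilon^2)$. So (17) and the continuum equation give
$$\varepsilon^{d-1}\sum_\Lambda\big[\Phi(\varepsilon z,\zeta^0)-(f\cdot\varphi)(\varepsilon z)\big]\to0.$$
Subtracting and using Lemma 11, we obtain
$$\int_\Omega U_\varepsilon\cdot\operatorname{div}\mathbb C[\nabla\varphi]\to\int_{\partial\Omega}\sigma:\nabla\varphi . \tag{19}$$

*Strong convergence.* Let $\varphi\in C^2(\bar\Omega)$ be arbitrary and $v=\varphi(\varepsilon\,\cdot)/\varepsilon$. Linearise $\delta\mathcal E(Y^0+u)[v]=0$ in $u$, and use (7) and Lemma 4 with $G=K_0[\nabla\varphi(\varepsilon\,\cdot)\mathcal R]$. By (15), this gives
$$\Big|\int_\Omega\mathbb C[\nabla U_\varepsilon,\nabla\varphi]\Big|\lesssim\|\varphi\|_{C^1}\,\varepsilon^{d-1}\sum(\varepsilon+1_R+|Du|^2)+\|\varphi\|_{C^2}\,\varepsilon^d\|Du\|_1\lesssim\|\varphi\|_{C^1}+\varepsilon^{1/2}\|\varphi\|_{C^2}.$$
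By (15), the left side is also $O(\varepsilon^{-1/2}\|\varphi\|_{C^1})$. Apply the first bound to a mollification of $\varphi$ at scale $\varepsilon$, and the second to the remainder. We get
$$\Big|\int_\Omega\mathbb C[\nabla U_\varepsilon,\nabla\varphi]\Big|\lesssim\|\varphi\|_{C^{1,1/2}} . \tag{20}$$

Fix $q>2d$. For $k\in L^q(\Omega;\mathbb R^d)$, let $k_N$ be its $L^2$ projection onto $N$. By invariance, $N$ lies in the kernel of the linearised continuum problem. So (H1) gives a unique $\varphi_k\perp N$ with
$$-\operatorname{div}\mathbb C[\nabla\varphi_k]=k-k_N,\qquad\mathbb C[\nabla\varphi_k]n=0 .$$
Coercivity implies the complementing condition, so $\|\varphi_k\|_{W^{2,q}}\lesssim\|k\|_{L^q}$, and $\varphi_k$ is smooth when $k$ is [ADN]. Thus $k\mapsto\varphi_k$ is compact from $L^q$ to $C^{1,1/2}$. By (6), (15) and $\Pi u=0$,
$$\int_\Omega U_\varepsilon\cdot k=\int_\Omega\mathbb C[\nabla U_\varepsilon,\nabla\varphi_k]+O(\varepsilon^{1/2}\|k\|_{L^q}).$$

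By (19), this converges for smooth $k$. By (20) and compactness, it converges uniformly on the unit ball of $L^q$. Hence $U_\varepsilon$ converges strongly in $L^{q/(q-1)}$. Its limit $y_1$ is orthogonal to $N$ and satisfies (2). Testing (2) with the functions $\varphi_k$ proves uniqueness.

Finally, $\varepsilon IY^0(\cdot/\varepsilon)-y=O(\varepsilon^2)$ in $L^1$. This proves the expansion of the deformation. ∎

**Sharpness.** In the setting of Theorem 3, Lemma 9 and (16) give
$$\varepsilon^{d-1}\|Du_\varepsilon\|^2\to\int_{\partial\Omega}\int_0^\infty|\xi(x,\omega_{x,t})|^2\,dt\,dS .$$
This limit is positive for the free-standing crystals of Theorem 2(B), as soon as $\mathcal R$ extends beyond nearest neighbours.

To see this, let $\rho\in\mathcal R$ maximise $|A\rho|$. For a nonempty open set of pairs $(x,t)$, the atom at the origin of $\omega_{x,t}$ lacks exactly the bond $\rho$. If $\xi(x,\omega_{x,t})$ vanished, this atom would feel a force of size $|\phi_p'(\alpha_p|A\rho|)|\neq0$, contradicting (H2a). So the surface relaxation persists as $\varepsilon\to0$, and the rate $\varepsilon^{1/2}$ in Theorem 1 is optimal.

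## References

[ADN] S. Agmon, A. Douglis, L. Nirenberg, Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II, *Comm. Pure Appl. Math.* 17 (1964).

[AL] M. Avellaneda, F.-H. Lin, Compactness methods in the theory of homogenization, *Comm. Pure Appl. Math.* 40 (1987).

[BC] A. Braides, M. Cicalese, Surface energies in nonconvex discrete systems, *Math. Models Methods Appl. Sci.* 17 (2007).

[BLL] X. Blanc, C. Le Bris, P.-L. Lions, From molecular models to continuum mechanics, *Arch. Ration. Mech. Anal.* 164 (2002).

[BLO] A. Binder, M. Luskin, C. Ortner, Analysis of a predictor-corrector method for computationally efficient modeling of surface effects in 1D, arXiv:1605.05750.

[BS] J. Braun, B. Schmidt, Existence and convergence of solutions of the boundary value problem in atomistic and continuum nonlinear elasticity theory, arXiv:1604.00197.

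[BS13] J. Braun, B. Schmidt, On the passage from atomistic systems to nonlinear elasticity theory, arXiv:1107.4155.

[CDKM] S. Conti, G. Dolzmann, B. Kirchheim, S. Müller, Sufficient conditions for the validity of the Cauchy–Born rule close to SO(n), *J. Eur. Math. Soc.* 8 (2006).

[EM] W. E, P. Ming, Cauchy–Born rule and the stability of crystalline solids: static problems, *Arch. Ration. Mech. Anal.* 183 (2007).

[Er] J. L. Ericksen, On the Cauchy–Born rule, *Math. Mech. Solids* 13 (2008).

[FT] G. Friesecke, F. Theil, Validity and failure of the Cauchy–Born hypothesis in a two-dimensional mass-spring lattice, *J. Nonlinear Sci.* 12 (2002).

[GM] M. Gurtin, A. I. Murdoch, A continuum theory of elastic material surfaces, *Arch. Ration. Mech. Anal.* 57 (1975).

[GR] K. Gröger, L. Recke, Applications of differential calculus to quasilinear elliptic boundary value problems with non-smooth data, *NoDEA* 13 (2006).

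[JKST] S. Jansen, W. König, B. Schmidt, F. Theil, Surface energy and boundary layers for a chain of atoms at low temperature, arXiv:1904.06169.

[JMOP] K. Jayawardana, C. Mordacq, C. Ortner, H. S. Park, An analysis of surface relaxation in the surface Cauchy–Born model, arXiv:1112.0683.

[KP] C. Kenig, C. Prange, Uniform Lipschitz estimates in bumpy half-spaces, arXiv:1406.0344.

[McL] W. McLean, *Strongly Elliptic Systems and Boundary Integral Equations*, Cambridge University Press, 2000.

[OT] C. Ortner, F. Theil, Justification of the Cauchy–Born approximation of elastodynamics, *Arch. Ration. Mech. Anal.* 207 (2013); arXiv:1202.3858.

[Ro] P. Rosakis, Continuum surface energy from a lattice model, arXiv:1201.0712.

[Th] F. Theil, Surface energies in a two-dimensional mass-spring model for crystals, *ESAIM Math. Model. Numer. Anal.* 45 (2011).

[Zh] J. Zhuge, Regularity theory of elliptic systems in ε-scale flat domains, arXiv:2004.05208.
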